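# Finite-index limits, amenability, and the complexity of hyperfiniteness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Frisch, Shinko and Vidnyánszky proved that hyperfiniteness is $\mathbf\Sigma^1_2$-complete if some increasing union of hyperfinite equivalence relations is not hyperfinite. We obtain the same conclusion from a weaker hypothesis. In particular, it suffices that some treeable measure-hyperfinite relation is not hyperfinite, and for Borel forests this condition is also necessary. As part of the proof we show, unconditionally, that every measure-hyperfinite countable Borel equivalence relation is Borel amenable.

## 1. Introduction

Let $E$ be a countable Borel equivalence relation (CBER) on a standard Borel space $X$. It is

- *hyperfinite* if it is an increasing union of finite Borel equivalence relations, that is, ones with finite classes;
- *hyper-hyperfinite* if it is an increasing union of hyperfinite ones;
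- *measure-hyperfinite* if every Borel probability measure on $X$ has a conull Borel set on which $E$ is hyperfinite;
- *treeable* if it is the connectedness relation of a *Borel forest*, that is, a locally countable acyclic Borel graph.

A *field* is a Borel assignment $x\mapsto\lambda_x$ of a probability vector on $[x]_E$. The relation $E$ is *amenable* (Borel amenable, or 1-amenable [JKL]) if there are fields $\lambda^n$ with $\|\lambda^n_x-\lambda^n_y\|\to0$ whenever $xEy$. Norms of vectors are $\ell^1$ norms.

### Previous results

The hyperfinite CBERs form a $\mathbf\Sigma^1_2$ set in the codes, and its exact complexity is open. The best result I know is the following.

**Theorem** (Frisch–Shinko–Vidnyánszky [FSV]). *If some hyper-hyperfinite CBER is not hyperfinite, then the hyperfinite CBERs form a $\mathbf\Sigma^1_2$-complete set.*

Under $\mathbf\Sigma^1_2$-determinacy they also show that this set is either $\mathbf\Pi^1_1$ or $\mathbf\Sigma^1_2$-complete. In [FSV, Problem 5.1] they ask whether "hyper-hyperfinite" can be replaced by, among other properties, (1) measure-hyperfinite, (2) amenable, or (3) hyperfinite on every compact set. For the related property of finite Borel asymptotic dimension, completeness was proved by Grebík and Higgins [GH].

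Amenable relations are measure-hyperfinite [CFW]. The converse was known for continuous actions with amenable stabilizers on $\sigma$-compact Polish spaces [FKSV, Appendix A].

Whether treeable amenable relations are hyperfinite is an open problem [JKL, §6.4(C)]. Naryshkin and Vaccaro [NV] proved it under an additional uniformity assumption.

### New results

A *patch* is a nonempty finite subset of an $E$-class.

**Definition.** $E$ is a *$k$-limit* if there are hyperfinite Borel equivalence relations $R_n\subseteq E$ on $X$ such that every patch meets at most $k$ classes of $R_n$ for all but finitely many $n$.

The 1-limits are exactly the hyper-hyperfinite relations, as one sees by considering $\bigcap_{m\ge n}R_m$. So the theorem of [FSV] is the case $k=1$ of the following.

**Theorem A.** *If for some $k$ there is a $k$-limit that is not hyperfinite, then the hyperfinite CBERs form a $\mathbf\Sigma^1_2$-complete set. In particular, this holds if there is a non-hyperfinite CBER of any of these kinds:*

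*(a) treeable and measure-hyperfinite;*

*(b) measure-hyperfinite and induced by a free Borel action of a hyperbolic group;*

*(c) generated by a locally finite Borel graph of finite asymptotic separation index.*

To my knowledge, none of these three classes is known to consist of hyper-hyperfinite relations. For (c), see [W, Problem 1]. Parts (a) and (b) rest on an unconditional theorem.

**Theorem B.** *A CBER is measure-hyperfinite if and only if it is amenable.*

Fréchet-amenable relations are measure-hyperfinite [JKL, §2], so the transfinite hierarchy of $\alpha$-amenability from [JKL] collapses to its first level. Theorem B also shows that parts (1) and (2) of [FSV, Problem 5.1] are the same question.

A relation that is hyperfinite on every compact set is measure-hyperfinite, by inner regularity. Thus Theorem A answers parts (1)–(3) positively for treeable relations and for free actions of hyperbolic groups. In these two settings the implication becomes an equivalence, with no determinacy assumption.

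**Theorem C.** *Let $\mathcal C$ be the class of Borel forests, or the class of free Borel actions of a fixed hyperbolic group, on Borel subsets of $\mathbb N^{\mathbb N}$. If every measure-hyperfinite member of $\mathcal C$ is hyperfinite, then the hyperfinite members of $\mathcal C$ form a $\mathbf\Pi^1_1$ set. Otherwise they form a $\mathbf\Sigma^1_2$-complete set.*

Hence [JKL, §6.4(C)] has a positive answer if and only if hyperfiniteness of Borel forests is $\mathbf\Pi^1_1$.

Like the theorem it extends, Theorem A is conditional. An unconditional version would separate measure-hyperfiniteness from hyperfiniteness. I do not prove that, nor do I settle [FSV, Problem 5.1(1)] for arbitrary CBERs.

## 2. Preliminaries

We use the following standard facts ([DJK, §§5, 8], [JKL, §1]).

**(H1)** Hyperfiniteness passes to Borel subrelations and restrictions. A CBER Borel reducible to a hyperfinite one is hyperfinite. If $E$ is hyperfinite on a Borel set meeting every class, or on each of countably many Borel sets covering $X$, then $E$ is hyperfinite.

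**(H2)** If $F\subseteq E$ is hyperfinite and every $E$-class contains finitely many $F$-classes, then $E$ is hyperfinite.

**(H3)** The equivalence relation generated by any of the following is hyperfinite: a countable-to-one Borel function, a Borel graph of degree at most 2, or a Borel action of a virtually cyclic group.

Put $P=\mathbb N^{\mathbb N}$, and define $\widehat E$ on $P\times X$ by
$$(p,x)\,\widehat E\,(q,y)\iff p=q\text{ and }xEy.$$
The next criterion is [FSV, Theorem 3.1], as applied in the proof of Theorem 2.1 there. It builds on [TV].

**Criterion.** *Suppose $E$ is not hyperfinite. Let $U\subseteq P\times X$ be a Borel set such that $\widehat E|U$ is hyperfinite and $\{p:(p,x)\notin U\}$ is $K_\sigma$ for each $x$. Then for every $\mathbf\Sigma^1_2$ set $C\subseteq\mathbb N^{\mathbb N}$ there is a Borel set $W\subseteq\mathbb N^{\mathbb N}\times P\times X$ with*
$$z\in C\iff \widehat E|W_z\text{ is hyperfinite}.\tag{1}$$
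*In particular, the hyperfinite CBERs form a $\mathbf\Sigma^1_2$-complete set.*

By the Feldman–Moore theorem, fix a Borel action of a countable group $\Gamma$ inducing $E$. Fix finite symmetric sets $\{1\}=B_0\subseteq B_1\subseteq\cdots$ with union $\Gamma$ and $B_iB_j\subseteq B_{i+j}$. Our constructions quantify only over countable sets and $E$-classes, so they preserve Borelness. Every finite Borel equivalence relation has a Borel selector.

## 3. Replacing double limits by single limits

We diagonalize at a speed that depends on the point but varies little within a class.

**Lemma 3.1.** *Given Borel maps $\tau_n:X\to\mathbb N$ for $n\in\mathbb N$, there are Borel maps $r_t:X\to\mathbb N$ for $t\in\mathbb N$ such that:*

*(i) $r_t(x)\to\infty$ as $t\to\infty$;*

*(ii) $|r_t(x)-r_t(\gamma x)|\le j$ for $\gamma\in B_j$;*

*(iii) $\tau_n(x)\le t$ whenever $n<r_t(x)$.*

*Proof.* Let $r_t(x)$ be the largest $r\le t$ such that $\tau_n(y)\le t$ for all $n<r$ and $y\in B_rx$. The value $r=0$ always qualifies, and each fixed $r$ qualifies for large $t$. This gives (i) and (iii).

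If $r\ge j$ qualifies for $x$ and $\gamma\in B_j$, then $r-j$ qualifies for $\gamma x$, because $B_{r-j}\gamma\subseteq B_r$. Symmetry gives (ii). ∎

**Lemma 3.2.** *Let $R_{n,m}\subseteq E$ be Borel equivalence relations on $X$. Call a patch $n$-small if it meets at most $k$ classes of $R_{n,m}$ for all large $m$. Suppose every patch is $n$-small for all large $n$.*

*Then there are Borel equivalence relations $Q_t\subseteq E$ such that every patch meets at most $2k$ classes of $Q_t$ for all large $t$. If all $R_{n,m}$ are finite, or all are hyperfinite, then so are the $Q_t$.*

*Proof.* Let $\tau_n(x)$ be the least $M$ such that every $n$-small subset of $B_nx$ meets at most $k$ classes of $R_{n,m}$ for all $m\ge M$. Take $r_t$ from Lemma 3.1 and put $n_t(x)=\lfloor\sqrt{r_t(x)}\rfloor$. Define
$$x\,Q_t\,y\iff n_t(x)=n_t(y)\ \text{ and }\ x\,R_{n_t(x),t}\,y.$$
This is a countable disjoint union of restrictions of the $R_{n,t}$, which proves the last assertion.

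Fix a patch $A$. By (i) and (ii), the oscillation of $\sqrt{r_t}$ on $A$ tends to 0. So for large $t$, the function $n_t$ takes at most two values on $A$.

For large $t$, each value $n=n_t(x)$ with $x\in A$ also has three properties: $A\subseteq B_nx$, the patch $A$ is $n$-small, and $n<r_t(x)$. By (iii), $A$ then meets at most $k$ classes of $R_{n,t}$. Hence it meets at most $2k$ classes of $Q_t$. ∎

For fields we can average instead of rounding, and nothing is lost.

**Lemma 3.3.** *Given fields $\lambda^{n,m}$, there are fields $\eta^t$ such that for all $xEy$,*
$$\limsup_t\|\eta^t_x-\eta^t_y\|\le\limsup_n\,\limsup_m\|\lambda^{n,m}_x-\lambda^{n,m}_y\|.$$

*Proof.* Put $a_n(x,y)=\limsup_m\|\lambda^{n,m}_x-\lambda^{n,m}_y\|$. Let $\tau_n(x)$ be the least $M$ such that
$$\|\lambda^{n,m}_x-\lambda^{n,m}_y\|\le a_n(x,y)+\tfrac1{n+1}\qquad\text{for all }m\ge M\text{ and }y\in B_nx.$$
Take $r_t$ from Lemma 3.1 and set
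$$\eta^t_x=\frac1{r_t(x)}\sum_{n<r_t(x)}\lambda^{n,t}_x,$$
with $\eta^t_x=\delta_x$ when $r_t(x)=0$.

Let $y\in B_jx$, and let $t$ be so large that $N=r_t(x)$ and $N'=r_t(y)$ are positive. The averages of the first $N$ and the first $N'$ terms of a sequence of probability vectors differ in norm by at most $2|N-N'|/\max(N,N')\le 2j/N$. Therefore
$$\|\eta^t_x-\eta^t_y\|\le\frac{2j}N+\frac1N\sum_{n<N}\|\lambda^{n,t}_x-\lambda^{n,t}_y\|\le\frac{4j}N+\frac1N\sum_{n<N}\Big(a_n(x,y)+\frac1{n+1}\Big).$$
In the second step we bounded the terms with $n<j$ by 2 and used (iii) for the others. Since $N\to\infty$, the upper limit is at most $\limsup_n a_n(x,y)$. ∎

## 4. Completeness from a non-hyperfinite $k$-limit

The next proof combines the tree of finite relations used in [FSV] with the finite-index merging argument of [CJMST, Theorem 7.1].

**Theorem 4.1.** *If $E$ is a non-hyperfinite $k$-limit, then the conclusions of the Criterion hold. The sections $W_z$ in (1) can be taken $\widehat E$-invariant.*

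*Proof.* Let $(R_n)$ witness that $E$ is a $k$-limit. Write each $R_n$ as an increasing union of finite Borel relations $R_{n,m}$. Lemma 3.2 gives finite Borel relations $Q_t\subseteq E$ such that every patch meets at most $2k$ classes of $Q_t$ for large $t$.

Define finite Borel equivalence relations $F_s\subseteq E$ for $s\in\mathbb N^{<\mathbb N}$ as follows. Let $F_\varnothing$ be equality. Given $F_s$, choose a Borel selector $\sigma_s$ for it and put
$$x\,F_{s^\frown t}\,y\iff\sigma_s(x)\,Q_t\,\sigma_s(y).$$
Each new class is a finite union of $F_s$-classes. For $p\in P$ let $F_p=\bigcup_nF_{p|n}$, and put
$$U=\{(p,x):[x]_E\text{ contains at most }2k\text{ classes of }F_p\}.$$
This set is Borel and $\widehat E$-invariant.

The relation $\{((p,x),(p,y)):xF_py\}$ is the increasing union of the finite Borel relations defined in the same way from the $F_{p|n}$. On $U$ it has finite index in $\widehat E$. So $\widehat E|U$ is hyperfinite by (H2).

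For a patch $A$ of size $2k+1$, consider the tree
$$T_A=\{s:\text{the points of }A\text{ are pairwise }F_s\text{-inequivalent}\}.$$
If $s\in T_A$, then $\sigma_s(A)$ is a patch of size $2k+1$. For every large $t$, two of its points are $Q_t$-related, so $s^\frown t\notin T_A$. Thus $T_A$ is finitely branching, and its set of branches $[T_A]$ is compact. It follows that
$$\{p:(p,x)\notin U\}=\bigcup\big\{[T_A]:A\subseteq[x]_E,\ |A|=2k+1\big\}$$
is $K_\sigma$, and the Criterion applies.

Finally, replace $W$ by its saturation under the action of $\Gamma$ on the last coordinate. The saturation is Borel, and (1) is preserved by (H1). ∎

## 5. Proof of Theorem B

Amenability implies measure-hyperfiniteness by [CFW]; see also [JKL, §2]. For the converse, Steps 1 and 2 are the familiar passage from measurewise to topological amenability (compare [AR] and [FKSV, Appendix A]). Step 3 removes compactness, using Lemma 3.3 and the argument of Choquet's capacitability theorem.

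For a field $\lambda$, put
$$d_n(\lambda)(x)=\max_{\gamma\in B_n}\|\lambda_x-\lambda_{\gamma x}\|.$$
This is convex in $\lambda$.

Fix a countable algebra $\mathcal A$ generating the Borel sets of $X$. Call $c:X\to\Gamma$ *simple* if it has finite range and its fibers lie in $\mathcal A$. Let $\Lambda$ be the countable set of rational convex combinations of the fields $x\mapsto\delta_{c(x)x}$ with $c$ simple.

**Step 1.** *If $E$ is measure-hyperfinite, then*
$$\inf_{\lambda\in\Lambda}\int d_n(\lambda)\,d\mu=0\quad\text{for every }n\text{ and every Borel probability measure }\mu.\tag{2}$$

Fix $n$, $\mu$ and $\varepsilon>0$, and let $\nu=|B_n|^{-1}\sum_{\gamma\in B_n}\gamma_*\mu$. Since $E$ is hyperfinite on a $\nu$-conull set, there is a finite Borel relation $F\subseteq E$ such that $B_nx$ lies in one $F$-class for all $x$ outside a set of $\mu$-measure less than $\varepsilon/4$.

Write a Borel selector for $F$ as $x\mapsto c_0(x)x$, with $c_0:X\to\Gamma$ Borel. Choose a simple $c$ with $\nu(c\ne c_0)<\varepsilon/(4|B_n|)$, and let $\lambda_x=\delta_{c(x)x}$. Then $d_n(\lambda)$ is at most 2, and it vanishes outside a set of $\mu$-measure less than $\varepsilon/2$. This proves (2).

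From now on we use only (2). Give $X$ a Polish topology, with the same Borel sets, in which the countably many functions $d_n(\lambda)$ with $\lambda\in\Lambda$ and $n\in\mathbb N$ are continuous [K, §13]. Fix $n$ and $\varepsilon>0$.

**Step 2.** *For every compact $K\subseteq X$ there is $\lambda\in\Lambda$ with $d_n(\lambda)<\varepsilon$ on $K$.*

Assume $K\neq\varnothing$, and let
$$O=\{f\in C(K,\mathbb R):f>d_n(\lambda)\text{ on }K\text{ for some }\lambda\in\Lambda\}.$$
This set is nonempty, open and upward closed. It is convex, because $d_n$ is convex and the strict inequalities allow us to approximate coefficients by rationals.

Suppose the constant $\varepsilon$ is not in $O$. By Hahn–Banach there is a nonzero continuous functional $L$ with $L(f)>L(\varepsilon)$ for all $f\in O$. Since $O$ is upward closed, $L$ is positive. After normalization it is integration against a probability measure $\mu$ on $K$. Then $\int d_n(\lambda)\,d\mu\ge\varepsilon$ for all $\lambda\in\Lambda$, contradicting (2).

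**Step 3.** Call $Y\subseteq X$ *good* if there are fields $\lambda^m$, not necessarily in $\Lambda$, with
$$\limsup_m d_n(\lambda^m)(x)\le\varepsilon\quad\text{for all }x\in Y.$$
*Then $X$ is good.*

Subsets of good sets are good. By Step 2, every compact set has a good open neighborhood. By Lemma 3.3, the union of an increasing sequence of good sets is good.

Suppose $X$ is not good, and fix a complete compatible metric. Using separability and closure under increasing unions, choose closed sets $X=C_0\supseteq C_1\supseteq\cdots$, none of them good, such that $C_{j+1}$ is the intersection of $C_j$ with a finite union of closed balls of radius $2^{-j}$.

The set $K=\bigcap_jC_j$ is closed and totally bounded, hence compact. Let $V\supseteq K$ be open and good. Since $C_j$ is not good, we can pick $x_j\in C_j\setminus V$. The sequence $(x_j)$ is totally bounded, so a subsequence converges. Its limit lies in $K\setminus V$, which is a contradiction.

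**Step 4.** For each $n$, apply Step 3 with $\varepsilon=1/(n+1)$ to obtain fields $(\lambda^{n,m})_m$. For $xEy$ we have
$$\limsup_n\limsup_m\|\lambda^{n,m}_x-\lambda^{n,m}_y\|=0.$$
Lemma 3.3 now gives a sequence of fields witnessing that $E$ is amenable. ∎

The proof also shows that (2) is equivalent to measure-hyperfiniteness.

## 6. Treeable relations

**Proposition 6.1.** *Every treeable amenable CBER is a 3-limit.*

Using amenability to find directions in a tree goes back to Adams [A]. Borel partial orientations of this kind are used in [NV].

*Proof.* Let $T$ be a Borel forest generating $E$. To each field $\lambda$ we associate a hyperfinite relation $R(\lambda)\subseteq E$ with the following property.

> $(*)$ If $A$ is a finite subtree and $\|\lambda_x-\lambda_y\|<0.01$ for all $x,y\in A$, then $A$ meets at most three classes of $R(\lambda)$.

Every patch lies in a finite subtree. So if $(\lambda^n)$ witnesses amenability, the relations $R(\lambda^n)$ prove the proposition.

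**Construction.** For an edge $xy$, let $H(x,y)$ be the component containing $y$ after that edge is deleted. Put
$$w(x,y)=\tfrac12\big(\lambda_x(H(x,y))+\lambda_y(H(x,y))\big),$$
so that $w(x,y)+w(y,x)=1$.

Call the edge *regular* if $\|\lambda_x-\lambda_y\|<0.01$. In that case $|w(x,y)-\lambda_x(H(x,y))|<0.01$. Call the step $(x,y)$ *heavy* if the edge is regular and $w(x,y)\ge0.4$. Each regular edge is of one of two kinds:

- It is *balanced* if both of its steps are heavy.
- It is an *arrow* $x\to y$ if only $(x,y)$ is heavy. Then $w(x,y)>0.6$.

For fixed $x$, the sets $H(x,y)$ are pairwise disjoint. Hence at most two heavy steps, and at most one arrow, start at $x$.

A *spine* is a component of the graph of balanced edges. It is a finite or infinite path, possibly a single vertex. An arrow can leave a spine only from an endpoint, so at most two arrows leave it. If two do, the spine is a finite path with distinct endpoints and one arrow at each end. We call both of these arrows *exceptional*.

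Let $R(\lambda)$ be generated by the balanced edges and the non-exceptional arrows.

**Hyperfiniteness.** Let $Z$ be the union of the spines with zero or two outgoing arrows. Define a countable-to-one Borel map $f$ as follows. It is the identity on $Z$. On a spine with exactly one outgoing arrow $u\to v$, it sends $u$ to $v$ and moves every other vertex one step toward $u$. Then $R(\lambda)$ is generated by $f$ and the balanced edges in $Z$.

The set $Y=\bigcup_jf^{-j}(Z)$ is $R(\lambda)$-invariant. Outside $Y$, the relation is generated by $f$. On $Y$, the map sending $x$ to the eventual value of $f^j(x)$ reduces it to the relation of lying in the same spine. By (H1) and (H3), $R(\lambda)$ is hyperfinite.

**Proof of $(*)$.** All edges of $A$ are regular, so it suffices to show that at most two are exceptional.

Fix $a\in A$, and measure mass using $\lambda_a$. If $x\in A$ and $xy$ is regular, then the mass of $H(x,y)$ is within $0.02$ of $w(x,y)$, even if $y\notin A$. So this mass exceeds $0.38$ if $(x,y)$ is heavy, and exceeds $0.58$ if $x\to y$.

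Let $x\to y$ be an exceptional arrow in $A$. Its *front* $H(x,y)$ has mass greater than $0.58$. Its *back* $H(y,x)$ has mass greater than $0.38$, since it contains $H(x,x^-)$, where $x^-$ is the neighbor of $x$ in its spine. As $3\cdot0.38>1$, it suffices to show that distinct exceptional arrows $x\to y$ and $x'\to y'$ in $A$ have disjoint backs.

Each of the two edges has an *outer side*, namely the side not containing the other edge. The two outer sides are disjoint, so they cannot both be fronts. If both are backs, we are done. Otherwise, by symmetry, they are $H(y,x)$ and $H(x',y')$. Their total mass then exceeds $0.96$, and we derive a contradiction.

Let $x'=u_0,u_1,\dots,u_q=y,u_{q+1}=x$ be the path from $x'$ to $x$. It lies in $A$. Let $x'=v_0,\dots,v_l$ be the spine of $x'$, and let $v_l\to v_{l+1}$ be its other outgoing arrow. The path $y',v_0,\dots,v_{l+1}$ does not backtrack, and every step $(v_i,v_{i+1})$ is heavy.

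Suppose the sequences $u$ and $v$ agree through index $i\le\min(l,q)$. If $v_{i+1}\ne u_{i+1}$, then $H(v_i,v_{i+1})$ is disjoint from both outer sides and has mass greater than $0.38$, which is impossible. So $v_{i+1}=u_{i+1}$. Moreover $i<q$, because the step $(y,x)$ is not heavy.

By induction, $v_l=u_l\in A$. But then $H(v_l,v_{l+1})$ and $H(x',y')$ are disjoint sets, each of mass greater than $0.58$. This contradiction proves $(*)$. ∎

## 7. Hyperbolic groups

Let $\Gamma$ be a hyperbolic group with Gromov compactification $\overline\Gamma$. We use two known facts.

**(G1)** Every sequence of distinct elements of $\Gamma$ has a subsequence $(\gamma_i)$ and points $\xi,\zeta\in\partial\Gamma$ such that $\gamma_iz\to\xi$ uniformly on compact subsets of $\overline\Gamma\setminus\{\zeta\}$ [T].

**(G2)** There are an integer $N$, countable $\Gamma$-sets $V_j$ with virtually cyclic stabilizers, and continuous maps $a_j:\overline\Gamma\to\operatorname{Prob}(V_j)$ such that every $a_j(z)$ has support of size at most $N$, and
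$$\lim_{j\to\infty}\sup_z\|a_j(\gamma z)-\gamma a_j(z)\|=0\quad\text{for each }\gamma\in\Gamma.$$

Fact (G2) is the theorem of Bartels, Lück and Reich [BLR, Theorem 1.2], in its formulation by almost equivariant maps to simplicial complexes. See [B] and [NR, §4] for that formulation.

**Proposition 7.1.** *If $E$ is amenable and is induced by a free Borel action of $\Gamma$, then $E$ is a $(16N+2)$-limit.*

*Proof.* Let $(\lambda^m)$ witness amenability. Define $\nu^m_x\in\operatorname{Prob}(\Gamma)$ by $\nu^m_x(g)=\lambda^m_x(g^{-1}x)$. Then
$$\|\nu^m_{\gamma x}-\gamma\nu^m_x\|\to0\quad\text{for all }x\text{ and }\gamma.\tag{3}$$
Extend $a_j$ to $\operatorname{Prob}(\overline\Gamma)$ by integration. The estimate in (G2) persists. Put
$$C_j=\{\nu\in\operatorname{Prob}(\overline\Gamma):a_j(\nu)(v)\le\tfrac1{4N}\text{ for all }v\in V_j\}.$$
This set is weak\* compact. Its members have no atom of mass greater than $1/4$, because every $a_j(z)$ has a coordinate of size at least $1/N$.

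We claim that $D_j=\{\gamma:\gamma C_j\cap C_j\ne\varnothing\}$ is finite. Otherwise there are $\gamma_i,\xi,\zeta$ as in (G1) and measures $\nu_i$ with $\nu_i\to\nu\in C_j$ and $\gamma_i\nu_i\to\nu'\in C_j$. Choose closed neighborhoods $O$ of $\zeta$ and $O'$ of $\xi$ with $\nu(O)<1/3$ and $\nu'(O')<1/3$. For large $i$,
$$\nu_i(O)<\tfrac13,\qquad(\gamma_i\nu_i)(O')<\tfrac13,\qquad\gamma_i(\overline\Gamma\setminus O)\subseteq O'.$$
These three statements are incompatible, which proves the claim.

Given $j$ and $m$, let $Y=\{x:\nu^m_x\in C_j\}$. We define $R_{j,m}$ separately on $Y$ and on its complement.

- On $Y$, consider the graph joining $x,\gamma x\in Y$ for $\gamma\in D_j$. Its finite components are classes of $R_{j,m}$. All other points of $Y$ form singleton classes.
- For $x\notin Y$, let $v(x)$ be the first element of $V_j$, in a fixed enumeration, with $a_j(\nu^m_x)(v(x))>1/(4N)$. Relate $x,\gamma x\notin Y$ when $v(\gamma x)=\gamma v(x)$.

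On each fiber of $v$, the relation is contained in the orbit relation of a virtually cyclic group. So $R_{j,m}$ is hyperfinite by (H1) and (H3).

Fix a patch $A=Sx_0$, with $S\subseteq\Gamma$ finite. We count the classes it meets inside and outside $Y$.

*Inside $Y$.* Fix $j$. If $\gamma\notin D_j$, then $C_j$ and $\gamma C_j$ are disjoint compact sets. By (3), for each $x$ and all large $m$, the points $x$ and $\gamma x$ are not both in $Y$. Apply this to the finitely many $x\in A$ and $\gamma\in(D_j^2\cup SS^{-1})\setminus D_j$. For large $m$, the component of any $x\in A\cap Y$ is then the finite set $D_jx\cap Y$, and it contains $A\cap Y$. So $A\cap Y$ meets at most one class.

*Outside $Y$.* By (G2) and (3), for all large $j$ and then all large $m$,
$$\|a_j(\nu^m_{\gamma x_0})-\gamma a_j(\nu^m_{x_0})\|<\tfrac1{8N}\qquad\text{for all }\gamma\in S.$$
If $\gamma\in S$ and $\gamma x_0\notin Y$, it follows that $\gamma^{-1}v(\gamma x_0)$ has $a_j(\nu^m_{x_0})$-mass greater than $1/(8N)$. There are at most $8N$ such elements of $V_j$. Points of $A\setminus Y$ that give the same element are $R_{j,m}$-related.

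Thus Lemma 3.2 applies with $k=8N+1$. ∎

## 8. Proofs of Theorems A and C

*Proof of Theorem A.* The first assertion follows from Theorem 4.1. Relations of kinds (a) and (b) are $k$-limits for some $k$, by Theorem B and Propositions 6.1 and 7.1.

For (c), suppose the graph has asymptotic separation index at most $d$ [CJMST]. This means that for each $n$ there is a Borel partition $X=X_0\sqcup\dots\sqcup X_d$ such that joining points of the same part at distance at most $n$ gives a graph with finite components. Let $R_n$ have these components as its classes. A patch of diameter at most $n$ meets at most $d+1$ of them. So the relation is a $(d+1)$-limit. ∎

*Proof of Theorem C.* Membership in $\mathcal C$ is $\mathbf\Pi^1_1$ in the codes, and hyperfiniteness is $\mathbf\Sigma^1_2$ [FSV, §1].

We recall why measure-hyperfiniteness is $\mathbf\Pi^1_1$. By the effective Feldman–Moore theorem, a CBER with code $c$ is induced by a $\Delta^1_1(c)$ action of the free group of countably infinite rank. Condition (2) is $\Pi^1_1$ in a code for the action, and it is equivalent to measure-hyperfiniteness. Finally, $\Pi^1_1$ is closed under existential quantification over $\Delta^1_1(c)$ reals. This proves the first assertion.

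Now suppose that some member of $\mathcal C$ generates a relation $E$ on $X$ that is measure-hyperfinite but not hyperfinite. By Theorem B and Proposition 6.1 or 7.1, $E$ is a $k$-limit for some $k$. Given a $\mathbf\Sigma^1_2$ set $C$, take $W$ from Theorem 4.1.

Copy the forest or the action to each fiber $\{p\}\times X$, and restrict it to the invariant set $W_z$. After identifying $P\times X$ with $\mathbb N^{\mathbb N}$, this is a Borel family of members of $\mathcal C$ indexed by $z$. Its $z$-th member generates $\widehat E|W_z$, so it is hyperfinite exactly when $z\in C$. ∎
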